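\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
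\newcommand{\fA}{\mathfrak{A}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nD}[1]{\|#1\|_{\mathrm{D}}}
\newcommand{\nF}[1]{\|#1\|_{\varrho}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Landauer--B\"uttiker formalism with strong interactions]{On the Landauer--B\"uttiker formalism for strongly interacting samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite sample with an arbitrary number-conserving interaction, placed between two single-channel tight-binding leads, scatters elastically at low temperature. Its entropy converges to $\log g$ for an integer $g$, and on the thermal scale all correlations of the incoming and outgoing electrons become those of a mixture of $g$ non-interacting scatterers. Landauer--B\"uttiker formulas and the Wiedemann--Franz law follow. Nothing is assumed about the strength of the interaction or about bound states. The main step, valid for any number of leads, is a proof that the low-temperature limit is a conformally invariant boundary condition.
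\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{The question and its background}
The Landauer--B\"uttiker formalism \cite{La,Bu} treats a mesoscopic conductor as a scatterer which acts on each electron separately and does not change its energy. All transport coefficients are then determined by one unitary matrix. For independent electrons this picture has been fully justified \cite{CJM,AJPP,Ne}.

When the electrons interact inside the sample, the rigorous theory is mostly perturbative. Steady states and their linear response were constructed in \cite{FMU,JOP,CMP} for weak interactions and without bound states. By \cite{CMP}, the current has the Landauer--B\"uttiker form to first order in the interaction. Under the same two restrictions, Cornean and Marcelli \cite{CM} derived a Landauer--B\"uttiker formula for the self-consistent Hartree dynamics. They name strong interactions and bound states as the open cases.

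For the true many-body dynamics the picture cannot be exact, since an electron may lose energy by creating electron--hole pairs. What physicists expect, and use, is that it \emph{becomes} exact at low temperature, even for strong interactions \cite{Lg,No,MW,Og}. The arguments assume that the system is a local Fermi liquid. This is a serious assumption: it fails for the overscreened Kondo models \cite{NB}. Affleck and Ludwig \cite{AL1,AL2} replaced it by the weaker hypothesis that at low energy every impurity acts as a conformally invariant boundary condition. They also conjectured that the impurity entropy decreases with the temperature, which was later derived within continuum field theory \cite{FK,CST}. We know of no proof of either hypothesis for a general interacting sample.

\subsection{What is proved here?}
We work with the full many-body problem. Theorem \ref{thm:conf} establishes the conformal hypothesis for every sample and any number of leads. Theorem \ref{thm:main} shows that for two leads, which is the geometry of \cite{CM}, the only possible low-temperature limits are finite mixtures of non-interacting scatterers. The transport formulas are in Corollaries \ref{cor:LB} and \ref{cor:FL}.

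The proof has three parts. First we show that the specific heat of the sample controls the slow fluctuations of its energy and of its charge. The entropy is bounded below, so these fluctuations die out, and the outgoing charge and energy densities become equal to the incoming ones. Next, for two leads the Pauli principle implies that these two densities generate all bilinear observables which are invariant under $U(2)$ rotations of the leads. Together with causality, this makes the outgoing field a linear function of the incoming one. Finally, a comparison with finite leads counts the scattering matrices.

Several ideas come from elsewhere. Proposition \ref{prop:heat} is a lattice counterpart of the gradient formula of Friedan and Konechny \cite{FK}. The algebra behind Proposition \ref{prop:bil} is the case $c=2$ of a theorem of Frenkel, Kac, Radul and Wang \cite{FKRW}. Section \ref{sec:s} is in the spirit of the Doplicher--Roberts reconstruction \cite{DR}, and Section \ref{sec:count} implements Cardy's consistency condition \cite{Ca}. The outcome is what the classification of conformal boundary states in \cite{GRW} leads one to expect. Charge and energy transmission through interfaces which are assumed to be conformal are compared in \cite{FKOT}. None of these works is used as an input.

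The rest of this section contains the setting and the statements. Sections \ref{sec2} and \ref{sec3} prove the two theorems and Section \ref{sec4} the corollaries. In Appendix \ref{ApA} we integrate out the leads, and Appendix \ref{ApB} contains the estimates for decoupled leads.

\subsection{The sample and the leads}
There are $M$ leads, each with one-particle space $\ell^2(\N)$, $\N=\{1,2,\dots\}$, and Hamiltonian
\[
(h\psi)(n)=\psi(n+1)+\psi(n-1),\qquad \psi(0):=0.
\]
We write $a_j(\cdot)$ and $\dG_j(\cdot)$ for the annihilation operators and the second quantization in lead $j$, and $\dG=\sum_j\dG_j$. The sample has $N\geq M$ orbitals, with annihilation operators $d_1,\dots,d_N$ and number operator $\cN_S$. Its Hamiltonian $H_S$ is \emph{any} self-adjoint polynomial in the $d_k,d_k^*$ which commutes with $\cN_S$. We fix a chemical potential inside the band,
\[
\mu=2\cos k_F,\qquad 0<k_F<\pi,\qquad v:=2\sin k_F,
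\]
and define
\begin{equation}\label{eq:K}
K:=H_S-\mu\cN_S+\dG(h-\mu)+\sum_{j=1}^M\big(a_j^*(\delta_1)d_j+d_j^*a_j(\delta_1)\big).
\end{equation}
The dynamics is $\tau^t(A)=\ex^{\iu tK}A\,\ex^{-\iu tK}$, and $\cN$ is the total number operator. The special form of the contacts is no restriction. Any compactly supported coupling, such as the one of \cite{CM}, takes this form once finitely many sites of each lead are counted as part of the sample.

\subsection{The equilibrium state and the entropy of the sample}
Let $K_\Lambda$ be \eqref{eq:K} with the leads cut to $\{1,\dots,\Lambda\}$, and let $\omega_{\beta,\Lambda}$ be its Gibbs state. A superscript $0$ always refers to the decoupled leads, without the sample. We put
\[
R_\Lambda(\beta,\mu):=\frac{\Tr\ex^{-\beta K_\Lambda}}{\Tr\ex^{-\beta K^0_\Lambda}},\qquad R:=\lim_{\Lambda\to\infty}R_\Lambda,\qquad \omega_\beta:=\lim_{\Lambda\to\infty}\omega_{\beta,\Lambda}.
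\]
The limits exist by Section \ref{sec:comp}. By $\omega_\infty$ we mean any weak-$*$ limit point of $\omega_\beta$ as $\beta\to\infty$. The entropy of the sample is
\[
S(\beta):=(1-\beta\partial_\beta)\log R(\beta,\mu).
\]
We also need the truncated Duhamel product and its seminorm,
\[
(A;B):=\int_0^1\omega_\beta\big(A^*\tau^{\iu u\beta}(B)\big)\,\di u-\omega_\beta(A^*)\omega_\beta(B),\qquad \nD{A}^2:=(A;A).
\]

\subsection{Incoming and outgoing electrons}
Let $L:=v\beta$ be the thermal length. To $\varphi\in C_c^\infty(\R\setminus\{0\})$ we associate the wave packet
\[
\varphi^\beta(n):=L^{-1/2}\big(\varphi(n/L)\,\ex^{-\iu k_Fn}-\varphi(-n/L)\,\ex^{\iu k_Fn}\big),\qquad n\in\N .
\]
The part of $\varphi$ on the negative half-line moves towards the sample, and the other part moves away from it. Let $P:=-\iu\partial_x$ and $\varphi_t:=\ex^{\iu tP}\varphi=\varphi(\cdot+t)$. For $\varphi\in C_c^\infty(\R)$ we choose $t$ with $\supp\varphi\subset(-t,t)$ and set
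\begin{equation}\label{eq:inout}
a_j^{\inn}(\varphi):=\tau^{-t\beta}\big(a_j((\varphi_t)^\beta)\big),\qquad
a_j^{\out}(\varphi):=\tau^{t\beta}\big(a_j((\varphi_{-t})^\beta)\big).
\end{equation}
Another choice of $t$ changes these operators by $\Or(1/\beta)$ in norm, see \eqref{eq:prop}. Expectations of polynomials in the fields \eqref{eq:inout} and their adjoints encode all multi-particle scattering processes at energies of order $1/\beta$.

We compare them with those of an \emph{ideal scatterer} $s\in U(M)$ at inverse temperature $b\in(0,\infty]$. Let $\varrho(y):=(1+\ex^y)^{-1}$. We denote by $\omega_{s,b}$ the state in which the $a_j^{\inn}$ are canonical Fermi fields over $L^2(\R)$, gauge-invariant and quasi-free with density $\varrho(bP)$, and in which
\[
a_j^{\out}(\varphi)=\sum_k s_{jk}\,a_k^{\inn}(\varphi).
\]

\subsection{The main results}

\begin{theorem}\label{thm:main}
Let $M=2$, and let $N$, $H_S$ and $\mu\in(-2,2)$ be arbitrary. There exist an integer $g\geq1$ and matrices $s_1(\beta),\dots,s_g(\beta)\in U(2)$ such that the following holds as $\beta\to\infty$.

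\noindent{\rm (a)} $S(\beta)\to\log g$.

\noindent{\rm (b)} For every polynomial $X$ in the fields \eqref{eq:inout} and their adjoints,
\[
\omega_\beta(X)-\frac1g\sum_{i=1}^g\omega_{s_i(\beta),1}(X)\to0 .
\]

\noindent{\rm (c)} Let $\beta'=\beta'(\beta)\in[\beta,\infty]$ satisfy $\beta'/\beta\to b\in[1,\infty]$. Then there are probability vectors $(p_i(\beta))_{i\le g}$ such that for every such $X$, still formed on the scale $\beta$,
\[
\omega_{\beta'}(X)-\sum_{i=1}^gp_i(\beta)\,\omega_{s_i(\beta),b}(X)\to0 .
\]
\end{theorem}

Part (c) includes low-energy scattering at zero temperature.

To state the second theorem, we call $p=\sum_i|\varphi_i\rangle\langle\chi_i|$ \emph{elementary} if the sum is finite and $\varphi_i,\chi_i\in C_c^\infty(\R)$. For $\sharp\in\{\inn,\out\}$ we put
\[
B_j^\sharp(p):=\sum_i a_j^\sharp(\varphi_i)^*a_j^\sharp(\chi_i),\qquad B^\sharp(p):=\sum_jB^\sharp_j(p).
\]
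For an operator $p$ with kernel $\hat p$ in the spectral representation of $P$, let
\[
\nF{p}^2:=\iint|\hat p(y,y')|^2\,(1-\varrho(y))\,\varrho(y')\,\di y\,\di y' .
\]
The charge and energy densities, smeared with $f\in C_c^\infty(\R)$, correspond to
\[
D_0(f):=f,\qquad D_1(f):=\tfrac12(fP+Pf).
\]
Both are $\nF{\cdot}$-limits of elementary operators (Lemma \ref{lem:approx}).

\begin{theorem}\label{thm:conf}
Let $M$, $N$, $H_S$ and $\mu\in(-2,2)$ be arbitrary.

\noindent{\rm (a)} $S(\beta)$ has a finite limit and $\beta S'(\beta)\to0$ as $\beta\to\infty$. There are constants $C$ and $\beta_0$, locally uniform in $H_S$, such that $S(\beta')\leq S(\beta)+C\beta^{-1/2}$ for $\beta'\geq\beta\geq\beta_0$.

\noindent{\rm (b)} The total outgoing charge and energy densities become equal to the incoming ones. That is, for $k\in\{0,1\}$, $f\in C_c^\infty(\R)$ and every elementary $p$,
\[
\limsup_{\beta\to\infty}\omega_\beta\big(|B^{\out}(p)-B^{\inn}(p)|^2\big)\leq4M\,\nF{p-D_k(f)}^2 .
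\]
\end{theorem}

For $k=1$, part (b) is the gluing condition on the stress tensor which defines a conformal boundary condition.

\begin{remark}
We comment on the scope of these statements.
\begin{itemize}
\item The mixture cannot be avoided. Take an orbital which does not hop, but whose occupation shifts the potential of an otherwise non-interacting sample. Its energy can be tuned so that the two sectors have the same ground-state energy, while their scattering matrices differ.
\item By Theorem \ref{thm:conf}(a), $\log g\leq S(\beta)+C\beta^{-1/2}$. Since $S(\beta)$ is continuous in $H_S$, the case $g=1$ of a single scattering matrix is an open condition, which can be checked at one finite temperature. We do not prove that it is generic.
\item Theorem \ref{thm:main} is expected to be false for $M=3$, where a residual entropy $\log\sqrt3$ is predicted \cite{FG}. Each spin direction counts as a lead, so the two-channel Kondo model has $M=4$.
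\item We obtain no rate of convergence, and we do not prove that the $s_i(\beta)$ converge. Our results concern times which are arbitrary fixed multiples of $\beta$. We do not treat the limit $t\to\infty$ at fixed $\beta$.
\end{itemize}
\end{remark}

We turn to transport. Fix a real even $\vartheta\in C_c^\infty((-1,1))$ which equals $1$ near $0$. For a length $\ell$ let
\[
\theta(n):=\vartheta(n/\ell),\qquad\eta:=1-\theta,\qquad \xi_\mu:=\tfrac12\big((h-\mu)\eta+\eta(h-\mu)\big).
\]
Then $\dG_j(\eta)$ and $\dG_j(\xi_\mu)$ are the charge and the heat contained in lead $j$ beyond the distance $\ell$. The corresponding currents, in thermal units, are the local observables
\begin{equation}\label{eq:Y}
Y^{(0)}_j:=\iu\beta\,[K,\dG_j(\eta)],\qquad Y_j^{(1)}:=\iu\beta^2\,[K,\dG_j(\xi_\mu)].
\end{equation}
With $\ell=L$ we define the Green--Kubo coefficients
\[
\mathsf L_{kl}(\beta,t):=-\int_0^t\big(Y_1^{(l)};\tau^{u\beta}(Y_2^{(k)})\big)\,\di u,\qquad k,l\in\{0,1\}.
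\]
They give the linear response of the currents into lead $2$, at time $t\beta$, to an initial change of the chemical potential and of the temperature in lead $1$. Thus $\mathsf L_{00}$ is the electric conductance, and $\mathsf L_{11}/\beta$ is the thermal conductance.

\begin{corollary}\label{cor:LB}
Let $M=2$ and $\cT(\beta):=g^{-1}\sum_i|s_i(\beta)_{21}|^2\in[0,1]$.

\noindent{\rm (a)} For every $t\geq2$, as $\beta\to\infty$,
\[
\mathsf L_{00}=\frac{\cT(\beta)}{2\pi}+o(1),\qquad \mathsf L_{11}=\frac{\pi\,\cT(\beta)}{6}+o(1),\qquad \mathsf L_{01},\ \mathsf L_{10}=o(1).
\]
In particular the Wiedemann--Franz law $\mathsf L_{11}-\frac{\pi^2}3\mathsf L_{00}\to0$ holds.

\noindent{\rm (b)} Let $A$ be a polynomial in the incoming fields which changes the charge of each lead by a definite amount. Put $n_j^\sharp:=\omega_\beta\big(A^*a_j^\sharp(\varphi)^*a_j^\sharp(\varphi)A\big)$. Then
\[
n_2^{\out}=\cT(\beta)\,n_1^{\inn}+(1-\cT(\beta))\,n_2^{\inn}+o(1).
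\]
\end{corollary}

Part (b) is Landauer's relation between occupation numbers, beyond linear response. The last corollary identifies the scattering matrix in terms of the interacting Green function of the contact sites,
\[
G_\beta(z)_{jk}:=\iu\int_0^\infty\ex^{\iu zt}\,\omega_\beta\big(\{\tau^t(d_j),d_k^*\}\big)\,\di t,\qquad \im z>0,\quad j,k\leq M.
\]

\begin{corollary}\label{cor:FL}
Let $M=2$ and $\im\zeta>0$. Then
\[
1+\iu v\,G_\beta(\zeta/\beta)=\frac1g\sum_{i=1}^gs_i(\beta)+o(1).
\]
If $g=1$, the left-hand side is therefore asymptotically unitary, and
\[
\mathsf L_{00}(\beta,t)=\frac{v^2}{2\pi}\,|G_\beta(\zeta/\beta)_{21}|^2+o(1),\qquad t\geq2 .
\]
\end{corollary}

This is the Fisher--Lee formula \cite{FL} for independent electrons, which \cite{MW,Og} extend to interacting samples under the Fermi-liquid assumption.

\section{Proof of Theorem \ref{thm:conf}}\label{sec2}

The constants $C,c>0$ may depend on $\mu$, $M$, $N$, an upper bound for $\|H_S\|$, and fixed test functions. A quantity is \emph{negligible} if it is $\Or(\beta^{-k})$ for every $k$. An observable has \emph{range} $\Lambda_0$ if it involves only the sample and the first $\Lambda_0$ sites of the leads.

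We need an auxiliary parameter $|\alpha|\leq1$. Let $\omega^\alpha_{\beta,\Lambda}$ be the state with density proportional to $\ex^{-\beta K_\Lambda+\alpha\cN}$. It is the Gibbs state at chemical potential $\mu+\alpha/\beta$.

\subsection{Changing the length of the leads}\label{sec:comp}
The following lemma is proved in Appendix \ref{ApA}.

\begin{lemma}\label{lem:comp}
For $\beta\geq1$ the limit $R$ exists and is positive, and
\begin{equation}\label{eq:comp}
|\log R_\Lambda-\log R|\leq C\,\frac{\beta}{\Lambda}\,\ex^{-c\Lambda/\beta},\qquad\Lambda\geq1 .
\end{equation}
Here $C,c$ are locally uniform in $\mu$ and depend neither on $N$ nor on $H_S$. Moreover, $\log R$ is locally Lipschitz in $\mu$, with a constant $\Or(N\beta)$.
\end{lemma}

Let $X=X^*$ be gauge-invariant and of range $\Lambda_0$. We may count the first $\Lambda_0$ sites as part of the sample, and apply \eqref{eq:comp} to both $K$ and $K-X/\beta$. By the Peierls--Bogoliubov and Golden--Thompson inequalities,
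\[
\omega_{\beta,\Lambda}(X)\leq\log\frac{\Tr\ex^{-\beta K_\Lambda+X}}{\Tr\ex^{-\beta K_\Lambda}}\leq\log\omega_{\beta,\Lambda}(\ex^X).
\]
Hence, if $\Lambda,\Lambda'\geq\Lambda_0+q\beta$ with $q\geq1$,
\begin{equation}\label{eq:contig}
\omega_{\beta,\Lambda}(X)\leq\log\omega_{\beta,\Lambda'}(\ex^X)+C\ex^{-cq}.
\end{equation}
Applying this to $\pm\ex^{-cq/2}X/\|X\|$ gives, with a new $c$,
\begin{equation}\label{eq:close}
|\omega_{\beta,\Lambda}(X)-\omega_{\beta,\Lambda'}(X)|\leq C\|X\|\,\ex^{-cq}.
\end{equation}
Gauge averaging extends \eqref{eq:close} to all $X$ of range $\Lambda_0$. So $\omega_\beta$ exists, and both estimates hold for $\Lambda'=\infty$. They also hold for the states $\omega^\alpha_{\beta,\Lambda}$.

Let $E_\Lambda$ and $E^0_\Lambda$ be the lowest eigenvalues of $K_\Lambda$ and $K^0_\Lambda$. We divide \eqref{eq:comp} by $\beta$ and let $\beta\to\infty$. This shows that $-\beta^{-1}\log R$ has a limit $\epsilon$, and that $|E_\Lambda-E^0_\Lambda-\epsilon|\leq C/\Lambda$. Define
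\[
F_{\alpha,\Lambda}(\beta):=\log R_\Lambda(\beta,\mu+\alpha/\beta)+\beta\epsilon,\qquad F_\alpha:=\lim_{\Lambda\to\infty}F_{\alpha,\Lambda}.
\]
Then $S=F_0-\beta F_0'$, and for all $\beta,\Lambda\geq1$,
\begin{equation}\label{eq:exc}
\log\Tr\ex^{-\beta(K_\Lambda-E_\Lambda)}=F_0(\beta)+\log\Tr\ex^{-\beta(K^0_\Lambda-E^0_\Lambda)}+\Or(\beta/\Lambda).
\end{equation}
The levels of a finite lead are $e(k):=2\cos k-\mu$ with $k\in\frac{\pi}{\Lambda+1}\{1,\dots,\Lambda\}$. Since $|e(k)|\geq c|k-k_F|$,
\begin{equation}\label{eq:levels}
\sum_k\log\big(1+\ex^{1-\beta|e(k)|}\big)\leq C(1+\Lambda/\beta).
\end{equation}
The left-hand side of \eqref{eq:exc} is non-negative. Taking $\Lambda=\lceil\beta\rceil$ and using the Lipschitz bound in $\mu$, we obtain for large $\beta$
\begin{equation}\label{eq:lower}
F_\alpha(\beta)\geq-C,\qquad F_\alpha(\beta)=o(\beta).
\end{equation}

To differentiate such estimates we use two elementary facts. The first is the Landau--Kolmogorov inequality on an interval of fixed length:
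\begin{equation}\label{eq:LK}
\|u'\|_\infty+\|u''\|_\infty\leq C\big(\|u\|_\infty+\|u\|_\infty^{1/3}\|u'''\|_\infty^{2/3}\big).
\end{equation}
We apply it to $F_{\alpha,\Lambda+1}-F_{\alpha,\Lambda}$ on $[\beta-1,\beta+1]$, where the third derivative is $\Or(\Lambda^3)$. It follows that $F_{\alpha,\Lambda}\to F_\alpha$ in $C^2_{\rm loc}$, locally uniformly in $H_S$, and that $F_\alpha''(\beta)-F_{\alpha,\Lambda}''(\beta)$ is negligible for $\Lambda\geq\beta^2$.

The second fact concerns the logarithm $A$ of the Laplace transform of a positive measure. If $|A|\leq q$ on an interval, with $q\geq1$, then on a fixed smaller interval
\begin{equation}\label{eq:cum}
|A''|\leq Cq^2,\qquad|A'''|\leq Cq^3 .
\end{equation}
Indeed, these derivatives are cumulants of a variable $x$ with $\mathbb E\,\ex^{c|x|}\leq2\ex^{2q}$.

\begin{lemma}\label{lem:alpha}
For every $x>0$, we have $\omega^\alpha_\beta(X)-\omega_\beta(X)\to0$ as $\alpha\to0$, uniformly in large $\beta$ and in $X$ of range $x\beta$ with $\|X\|\leq1$.
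\end{lemma}

\begin{proof}
Let $\Lambda=q\lceil\beta\rceil$ with $q\geq2x+2$. By Lemma \ref{lem:comp} and \eqref{eq:levels}, the function $\alpha\mapsto\log\Tr\ex^{-\beta K_\Lambda+\alpha\cN}$ is affine up to $\Or(q)$ on $[-1,1]$. By \eqref{eq:cum}, the relative entropy of $\omega^\alpha_{\beta,\Lambda}$ and $\omega_{\beta,\Lambda}$ is then $\Or(\alpha^2q^2)$ for $|\alpha|\le1/2$. Pinsker's inequality and \eqref{eq:close} bound the difference in question by $C(|\alpha|q+\ex^{-cq})$.
\end{proof}

\subsection{A formula for the specific heat}
In this subsection Duhamel products refer to $\omega^\alpha_{\beta,\Lambda}$. On gauge-invariant observables, $\cL:=\beta[K_\Lambda,\,\cdot\,]$ is self-adjoint for this product, and $\tau^{t\beta}=\ex^{\iu t\cL}$. The operator
\[
\Pi:=\frac{4\pi^2}{\cL^2+4\pi^2}
\]
selects frequencies which are at most of the order of the temperature. The energy and the charge within distance $\ell$ of the sample are
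\[
\cE:=K_\Lambda-\dG(\xi_\mu),\qquad\cQ:=\cN-\dG(\eta).
\]
The same definitions make sense for the decoupled leads. For a quantity $X$ defined in both systems we write $[X]:=X-X^0$.

An operator on one lead is \emph{admissible} if it is a linear combination, with a fixed number of terms and polynomially bounded coefficients, of
\begin{itemize}
\item the operators $h^k\eta h^l$ with $0\leq k,l\leq2$;
\item operators $|\varphi^\beta\rangle\langle\chi^\beta|$, where $\varphi,\chi$ are fixed and supported in the same one of the two open half-lines.
\end{itemize}
These operators act far from the sample and do not reflect electrons near the Fermi level. The next lemma, proved in Appendix \ref{ApA}, says that they do not feel the sample.

\begin{lemma}\label{lem:far}
Let $p,q$ be admissible. The following are negligible, uniformly in $|\alpha|\leq1$, $\sqrt\beta/2\leq\ell\leq4\beta$ and $\Lambda\geq\beta^2/2$:

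\noindent{\rm (i)} $\big[\omega^\alpha_{\beta,\Lambda}(\dG_j(p))\big]$ and $\big[(\dG_j(p);\dG_k(q))\big]$;

\noindent{\rm (ii)} $\big[(\dG(\xi_{\mu+\alpha/\beta});(1-\Pi)\,\dG(q))\big]$.
\end{lemma}

\begin{proposition}\label{prop:heat}
For $\sqrt\beta\leq\ell\leq2\beta$ and $\Lambda=\lceil\beta\rceil^2$,
\begin{equation}\label{eq:heat}
\beta^2F_\alpha''(\beta)=\nD{\Pi^{1/2}\beta\cE}^2+\alpha^2\nD{(1-\Pi)^{1/2}\cQ}^2+\Or(\ell/\beta).
\end{equation}
\end{proposition}

\begin{proof}
We write $\simeq$ for equality up to negligible terms. We have
\[
F_\alpha''\simeq F_{\alpha,\Lambda}''=[(K_\Lambda;K_\Lambda)].
\]
Keep $\ell$ and $\Lambda$ fixed, and consider $\beta'\mapsto[\omega^\alpha_{\beta',\Lambda}(\dG(\xi_\mu))]$ on $[\beta-1,\beta+1]$. This function is negligible by Lemma \ref{lem:far}(i), and its third derivative is $\Or(\Lambda^4)$. By \eqref{eq:LK}, its derivative $-[(K_\Lambda;\dG(\xi_\mu))]$ at $\beta$ is negligible. Using Lemma \ref{lem:far}(i) once more,
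\[
\beta^2F_\alpha''\simeq[(\beta\cE;\beta\cE)]=[(\beta\cE;\Pi\beta\cE)]+[(\beta\cE;(1-\Pi)\beta\cE)].
\]
The operator $1-\Pi$ annihilates $K_\Lambda$ and $\cN$. In the last term we may thus replace $\beta\cE$ by
\[
-\beta\,\dG(\xi_\mu)=-\beta\,\dG(\xi_{\mu+\alpha/\beta})-\alpha\,\dG(\eta).
\]
By Lemma \ref{lem:far}(ii), that term is $\simeq\alpha^2[(\cQ;(1-\Pi)\cQ)]$. Finally, the contributions of the decoupled leads are $\Or(\ell/\beta)$ by Lemma \ref{lem:free}(i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:conf}(a)}
We take $\ell=\sqrt\beta$ in \eqref{eq:heat} and get $\beta^2F_\alpha''\geq-C\beta^{-1/2}$. Since $S'=-\beta F_0''$, this proves the inequality for $S$. It also shows that $F_\alpha+C'\beta^{-1/2}$ is convex for large $\beta$. By \eqref{eq:lower}, this function is non-increasing and bounded below. Hence $F_\alpha$ has a finite limit $F_\alpha(\infty)$, and $\beta F_\alpha'\to0$. In particular $S(\beta)\to F_0(\infty)$.

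It remains to show that for each fixed $\alpha$,
\begin{equation}\label{eq:Cto0}
\beta^2F_\alpha''(\beta)\to0 .
\end{equation}
For $q\in\N$ and $t\in[\frac14,4]$ let $u_q(t):=F_{\alpha,q\lceil\beta\rceil}(t\beta)-F_\alpha(\infty)$. By Lemma \ref{lem:comp},
\[
|u_{q+1}-u_q|\leq C\ex^{-cq},\qquad|u_q|\leq C\ex^{-cq}+o(1).
\]
The function $u_q$ is the difference of the logarithms of two Laplace transforms. By \eqref{eq:levels}, the one belonging to the decoupled leads is affine up to $\Or(q)$. Since $u_q$ is bounded, so is the other. Thus $|u_q'''|\leq Cq^3$ on $[\frac12,2]$ by \eqref{eq:cum}. We apply \eqref{eq:LK} to $u_q$ and to all subsequent differences. This gives $\limsup_\beta|\beta^2F_\alpha''|\leq C\sum_{r\geq q}r^2\ex^{-cr/3}$, and $q$ is arbitrary. \qed

\subsection{The scaling limit}\label{sec:limit}
We fix a sequence $\beta\to\infty$ and a free ultrafilter on it. All limits in $\beta$ are now taken along the ultrafilter. We identify two bounded sequences of operators if their difference tends to zero in norm. In the resulting $C^*$-algebra, let $\fA$ be the subalgebra generated by the fields \eqref{eq:inout}, and let $\sigma_t$ be induced by $\tau^{t\beta}$.

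If $0\notin\supp\varphi$, then $[K,a_j^*(\varphi^\beta)]=a_j^*((h-\mu)\varphi^\beta)$ for large $\beta$. Taylor's formula gives $\beta(h-\mu)\varphi^\beta=(P\varphi)^\beta+\Or(1/\beta)$. Hence
\begin{equation}\label{eq:prop}
\tau^{t\beta}\big(a_j(\varphi^\beta)\big)=a_j\big((\varphi_t)^\beta\big)+\Or(1/\beta),
\end{equation}
as long as the support of $\varphi$ does not meet the origin during the translation. Moreover $\langle\varphi^\beta,\chi^\beta\rangle\to\langle\varphi,\chi\rangle$. So the following holds in $\fA$.
\begin{itemize}
\item Each of the families $a^{\inn}$ and $a^{\out}$ satisfies the CAR over $L^2(\R;\C^M)$.
\item $\sigma_t(a_j^\sharp(\varphi))=a_j^\sharp(\varphi_t)$, so that $\sigma$ is strongly continuous.
\item \emph{Causality}: if $\supp\varphi$ lies strictly to the left of $\supp\chi$, then $a_j^{\inn}(\varphi)$ anticommutes with $a_k^{\out}(\chi)$ and with its adjoint.
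\end{itemize}
For the last property one translates both functions until the origin separates their supports.

The Lieb--Robinson bound \cite{NSY} provides a velocity $v_*$ such that, for $X$ of range $\Lambda_0$, the evolutions of $X$ with $K$ and with $K_\Lambda$ differ in norm by at most $C\|X\|\Lambda_0\,\ex^{v_*|t|+\Lambda_0-\Lambda}$. So each polynomial in the fields has range $\Or(\beta)$, up to an error which vanishes in norm. Let $\omega^\alpha$ be the limit of $\omega^\alpha_{\beta,\Lambda}$ on $\fA$, and let $\omega$ be this limit for $\alpha=0$. By \eqref{eq:close}, the limit is the same for all choices of $\Lambda\in[\beta^2,\infty]$. By Lemma \ref{lem:alpha}, $\omega^\alpha\to\omega$ weakly as $\alpha\to0$.

We use three standard facts \cite[Chapter 5]{BR}. The KMS and ground-state conditions pass to limits. The cyclic vector of a KMS state is separating for the generated von Neumann algebra. A quasi-free dynamics on a CAR algebra has a unique KMS state at each temperature, and a unique ground state if its one-particle generator has trivial kernel.

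Thus $\omega^\alpha$ restricts, on the incoming and on the outgoing fields, to the quasi-free state with density $\varrho(P-\alpha)$. Let $(\cH_0,\Omega_0)$ be the GNS space of that quasi-free state, and $(\cH,\Omega)$ the one of $\omega^\alpha$. We obtain two isometries
\[
V_{\inn},V_{\out}:\cH_0\to\cH,\qquad V_\sharp X\Omega_0:=X^\sharp\Omega,
\]
where $X^\sharp$ is the polynomial $X$ evaluated on the fields $a^\sharp$. They intertwine the dynamics.

Let $B_j(p)$ and $B(p)$ be the bilinears on $\cH_0$, with their expectations subtracted. Wick's theorem gives $\|B(p)\Omega_0\|\leq\ex^{|\alpha|}\sqrt M\,\nF{p}$. So $B(D)\Omega_0$ is defined by continuity for every differential operator $D$ with coefficients in $C_c^\infty$.

For centred gauge-invariant observables, the spectral theorem and the KMS condition give
\[
(A;B)=\frac1\pi\int_\R\log\coth\frac{\pi|t|}2\;\omega^\alpha_{\beta,\Lambda}\big(\{A^*,\tau^{t\beta}(B)\}\big)\,\di t .
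\]
The kernel is integrable, so Duhamel products pass to the limits $\Lambda\to\infty$ and $\beta\to\infty$. On $\cH$ the limit is the form of the strictly positive operator $(1-\ex^{-\cL})/\cL$, where $\ex^{\iu t\cL}$ implements $\sigma_t$.

\begin{lemma}\label{lem:cur}
Let $\ell=\eps L$ with $0<\eps\leq1$, and $\Lambda\in[\beta^2,\infty]$. Put $w(x):=-\eps^{-1}\vartheta'(x/\eps)1_{x>0}$ and $\check w(x):=w(-x)$. Then the Duhamel products of the time translates of the currents $Y_j^{(k)}$ converge, locally uniformly in time, to those of the vectors
\[
V_{\out}B_j(D_k(w))\Omega_0-V_{\inn}B_j(D_k(\check w))\Omega_0 .
\]
\end{lemma}

\begin{proof}
Let $\delta>0$. By Lemma \ref{lem:approx} there are elementary operators $p_+$ and $p_-$, supported on the positive and negative half-lines, which are within $\delta$ of $D_k(w)$ and $D_k(\check w)$ in the norm \eqref{eq:w}. The observable $Y_j^{(k)}-B^{\out}_j(p_+)+B^{\inn}_j(p_-)$ is, up to $\Or(1/\beta)$, the second quantization of an admissible operator. By Lemma \ref{lem:far}(i), its Duhamel norm may be computed for the decoupled leads. By Lemma \ref{lem:free}(ii), the limit of this norm is at most $2\delta$. For the bounded observables $B_j^\sharp(p_\pm)$ convergence was noted above.
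\end{proof}

\subsection{Proof of Theorem \ref{thm:conf}(b)}
Let $\alpha\neq0$, $\ell=\eps L$ and $\Lambda=\lceil\beta\rceil^2$. By \eqref{eq:heat} and \eqref{eq:Cto0},
\[
\lim_\beta\Big(\nD{\Pi^{1/2}\beta\cE}^2+\alpha^2\nD{(1-\Pi)^{1/2}\cQ}^2\Big)\leq C\eps .
\]
We have $\sum_jY^{(0)}_j=-\iu\cL\cQ$ and $\sum_jY_j^{(1)}=-\iu\cL\beta\cE$. We apply $\int f(-t)\ex^{\iu t\cL}\di t$ to these identities. This operator is a Schwartz function of $\cL$. Its product with $\cL$ is therefore bounded by a multiple of $\Pi^{1/2}$, and also by a multiple of $(1-\Pi)^{1/2}$. Lemma \ref{lem:cur} gives
\[
\nD{V_{\out}B(D_k(f*w))\Omega_0-V_{\inn}B(D_k(f*\check w))\Omega_0}\leq C_f\sqrt\eps/|\alpha| .
\]
As $\eps\to0$, both $f*w$ and $f*\check w$ tend to $f$ in $C_c^\infty$. Thus
\begin{equation}\label{eq:glue}
(V_{\out}-V_{\inn})\,B(D_k(f))\Omega_0=0,\qquad k=0,1 .
\end{equation}

To reach $\alpha=0$, consider the seminorm $\delta_\alpha(p):=\|(V_{\out}-V_{\inn})B(p)\Omega_0\|$. It is bounded by $2\ex^{|\alpha|}\sqrt M\nF p$. For elementary $p$ we have
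\[
\delta_\alpha(p)^2=\omega^\alpha\big(|B^{\out}(p)-B^{\inn}(p)|^2\big),
\]
which is continuous at $\alpha=0$. By approximation, $\delta_\alpha(D_k(f))$ is continuous there too. So \eqref{eq:glue} holds for $\alpha=0$, and $\delta_0(p)=\delta_0(p-D_k(f))$. The sequence and the ultrafilter were arbitrary, which proves the claim. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec3}

From now on $M=2$ and $\alpha=0$. We keep the setting of Section \ref{sec:limit}, and let $\fA$ act on $\cH$.

\subsection{All invariant bilinears are conserved}

\begin{proposition}\label{prop:bil}
$B^{\out}(p)=B^{\inn}(p)$ on $\cH$ for every elementary $p$.
\end{proposition}

\begin{proof}
The closed subspace $\cD:=\ker(V_{\out}-V_{\inn})$ contains $\Omega_0$. Since $\Omega$ is separating, it suffices to show that $B(p)\Omega_0\in\cD$.

\emph{Step 1: fields at complex points.} The space $\cH_0$ is the Fock space of particles and holes. Write $a_j^*(\varphi)=\int\varphi\,\psi_j^*$. The vectors $\psi_j^*(z)\Omega_0$ and $\psi_j(z)\Omega_0$ have the wave functions
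\[
(2\pi)^{-1/2}\ex^{-\iu yz}\sqrt{1-\varrho(y)}\qquad\text{and}\qquad(2\pi)^{-1/2}\ex^{\iu yz}\sqrt{\varrho(y)} .
\]
They are holomorphic in the strip $-\frac12<\im z<0$. Both contractions $\langle\psi_j(z)\psi_j^*(w)\rangle$ and $\langle\psi_j^*(z)\psi_j(w)\rangle$ equal $\frac{\iu}{2\pi}\kappa(z-w)$, where
\[
\kappa(\zeta):=\frac{\pi}{\sinh\pi\zeta}=\frac1\zeta+\Or(\zeta).
\]
Define the two-particle vectors
\[
W(z,w):=\frac{2\pi}{\iu}\sum_j\psi_j^*(z)\Omega_0\wedge\psi_j(w)\Omega_0,\qquad W_{kl}(w):=(\partial_1^k\partial_2^lW)(w,w).
\]
Products of such vectors are wedge products. They commute with each other.

We write $A\equiv A'$ if $A(w)-A'(w)\in\cD$ throughout the strip. This relation can be differentiated. A holomorphic function takes its values in $\cD$ if and only if its distributional boundary value on $\R$ does, as one sees by pairing with $\cD^\perp$. So \eqref{eq:glue} says that $W_{00}\equiv0$ and $W_{10}\equiv W_{01}$. By differentiation,
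\begin{equation}\label{eq:low}
W_{00}\equiv W_{10}\equiv W_{01}\equiv0,\qquad W_{20}\equiv W_{02}\equiv-W_{11}.
\end{equation}

\emph{Step 2: $\cD$ is closed under operator products.} Let $X$ be a polynomial in the fields, $\Psi\in\cH_0$, and $Z\in\fA'$. Then
\[
\langle Z\Omega,V_\sharp X\Psi\rangle=\langle ZV_\sharp X^*\Omega_0,V_\sharp\Psi\rangle .
\]
The vectors $Z\Omega$ are dense. Therefore, if $\Psi\in\cD$, if $X_n^*\Omega_0$ converges to a vector in $\cD$, and if $X_n\Psi$ converges, then the limit of $X_n\Psi$ lies in $\cD$.

Suppose that $W_{mm}\equiv0$, where $m$ is $0$ or $1$. Let $\Psi\in\cD$ be a polynomial in the $W_{kl}(w)$. We take $X_n=B(p_n)$, where $p_n\to P^mfP^m$ as in Lemma \ref{lem:approx} and $f$ is real. By Wick's theorem, $X_n\Psi$ converges to a constant multiple of the boundary value, smeared with $f$, of
\begin{equation}\label{eq:OPE}
z\mapsto\mathbf W_{m}(z)\Psi,\qquad\mathbf W_m(z):=\frac{2\pi}{\iu}\sum_j:\!\partial^m\psi_j^*(z)\,\partial^m\psi_j(z)\!: .
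\end{equation}
Here \eqref{eq:OPE} stands for the finite sum over contractions. It is meromorphic in the strip, with a pole only at $z=w$. Its boundary value lies in $\cD$. Hence all its Laurent coefficients at $w$ lie in $\cD$.

\emph{Step 3: the Pauli principle.} Modulo multiples of $\Omega_0$, Wick's theorem gives
\[
\mathbf W_0(z)W(w,w')=W(z,z)W(w,w')+\kappa(z-w)W(z,w')-\kappa(z-w')W(w,z).
\]
We apply Step 2 with $m=0$ to $\Psi=W_{00},W_{10},W_{01}$ and read off the constant Laurent coefficients. Using \eqref{eq:low}, we find
\begin{align*}
W_{00}^2&\equiv W_{01}-W_{10}\equiv0,\\
W_{00}W_{10}&\equiv W_{11}-\tfrac12W_{20}\equiv\tfrac32W_{11},\\
W_{00}W_{01}&\equiv\tfrac12W_{02}-W_{11}\equiv-\tfrac32W_{11}.
\end{align*}
By the first line we may also take $\Psi=W_{00}^2$. The double contractions are then multiples of $W_{00}(w)$, and the constant coefficient gives
\[
W_{00}^3\equiv-2W_{00}(W_{10}-W_{01})\equiv-6\,W_{11}.
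\]
Each term of $W_{00}^3$ contains three of the vectors $\psi_j^*(w)\Omega_0$. There are only two of them, so $W_{00}^3=0$. We conclude that $W_{11}\equiv0$. This is the only place where the number of leads matters.

\emph{Step 4: induction.} Suppose that $W_{kl}\equiv0$. We may now use Step 2 with $m=1$. The single contractions in $\mathbf W_1(z)W(w,w')$ are
\[
\kappa'(z-w)\,\partial_1W(z,w')-\kappa'(z-w')\,\partial_2W(w,z).
\]
So the coefficient of $(z-w)^{-2}$ in $\mathbf W_1(z)W_{kl}(w)$ gives
\[
(k+1)W_{k+1,l}\equiv(l+1)W_{k,l+1}.
\]
Differentiating $W_{kl}\equiv0$ gives $W_{k+1,l}\equiv-W_{k,l+1}$. Hence both vectors lie in $\cD$, and by induction all $W_{kl}$ do. By Taylor's formula and analytic continuation, $W(z,w)\in\cD$ for all $z,w$ in the strip. The vectors $B(p)\Omega_0$ are boundary values of $W$.
\end{proof}

\subsection{The scattering matrix}\label{sec:s}
For a normalized $\chi\in C_c^\infty(\R)$ define
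\[
\mathbf s_{jk}(\chi):=\{a_j^{\out}(\chi),a_k^{\inn}(\chi)^*\}\in\fA .
\]
By causality and the CAR, $\mathbf s_{jk}(\chi)$ commutes with the incoming fields supported to the left of $\chi$. It also commutes with the outgoing fields supported to the right of $\chi$.

Let $\varphi$ be supported to the left of $\chi$, and $p:=|\chi\rangle\langle\varphi|$. We commute $a_j^{\out}(\chi)$ with both sides of $B^{\out}(p)=B^{\inn}(p)$ and use causality. On $\cH$ we get
\begin{equation}\label{eq:lin}
a_j^{\out}(\varphi)=\sum_k\mathbf s_{jk}(\chi)\,a_k^{\inn}(\varphi).
\end{equation}
If $\|\varphi\|=1$, the anticommutator of \eqref{eq:lin} with $a_k^{\inn}(\varphi)^*$ gives $\mathbf s(\varphi)=\mathbf s(\chi)$. Any two test functions have a common $\varphi$ to their left. So $\mathbf s:=\mathbf s(\chi)$ does not depend on $\chi$.

Moving $\chi$ far to the right or to the left, we see that the entries of $\mathbf s$ commute with all fields, and that \eqref{eq:lin} holds for all $\varphi$. The entries are invariant under $\sigma_t$. The CAR for $a^{\out}$ show that $\mathbf s$ is a unitary matrix.

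Let $m$ be the joint distribution of the entries in the state $\omega$, a probability measure on $U(2)$. For a continuous $f\geq0$, the functional $\omega(f(\mathbf s)\,\cdot\,)$ is a multiple of a KMS state. Its restriction to the incoming fields is therefore a multiple of the quasi-free state. This proves
\begin{equation}\label{eq:mix}
\omega=\int_{U(2)}\omega_{s,1}\,\di m(s).
\end{equation}

\subsection{Counting the scattering matrices}\label{sec:count}
We shall move operator identities from $\omega_\beta$ to other states, by the following \emph{transfer principle}. Let $\omega'_\beta$ be gauge-invariant states such that
\begin{equation}\label{eq:transfer}
\omega'_\beta(X)\leq\log\omega_\beta(\ex^X)+C
\end{equation}
for all gauge-invariant $X=X^*$ of range $x_0\beta$. If $Y$ is a bounded sequence of that range with $\omega_\beta(Y^*Y)\to0$, then $\omega'_\beta(Y^*Y)\to0$. To see this, let $X$ be $k$ times the gauge average of $Y^*Y$. Then $\omega_\beta(\ex^X)\to1$, so $\lim\omega'_\beta(Y^*Y)\leq C/k$ for every $k$.

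\begin{proposition}\label{prop:count}
The number $g:=\ex^{F_0(\infty)}$ is an integer, and $m=g^{-1}\sum_{i=1}^g\delta_{s_i}$ for some $s_i\in U(2)$.
\end{proposition}

\begin{proof}
\emph{Step 1: leads of thermal length.} Fix a large $x$. Let $\Lambda:=\lfloor xL\rfloor$ and $\widetilde K:=\beta(K_\Lambda-E_\Lambda)\geq0$. The rescaled levels $\beta e(k)$ of a decoupled lead converge to an arithmetic progression with step $\pi/x$. For every such progression and every $t>0$,
\begin{equation}\label{eq:prog}
\sum_y\log\big(1+\ex^{-t|y|}\big)=\frac{\pi x}{6t}+\Or(t/x).
\end{equation}
This is the trapezoidal rule for a function whose derivative has bounded variation. Now \eqref{eq:exc}, at inverse temperature $t\beta$, yields
\begin{equation}\label{eq:trace}
\lim_\beta\log\Tr\ex^{-t\widetilde K}=\log g+\frac{\pi x}{3t}+\Or(t/x),\qquad t>0 .
\end{equation}
In particular, the number of eigenvalues of $\widetilde K$ below any fixed value stays bounded.

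In the ultraproduct of the Fock spaces, let $\cK$ be the closed span of the sequences of $i$-th eigenvectors, for those $i$ for which the $i$-th eigenvalue has a finite limit. These limits define an operator $\widetilde K_\infty\geq0$ on $\cK$ with discrete spectrum. The bound \eqref{eq:trace} at $t/2$ controls the tail of the trace at $t$. So the traces and the Gibbs states of $\widetilde K$ converge to those of $\widetilde K_\infty$.

A bounded sequence of operators whose commutators with $\widetilde K$ are bounded leaves $\cK$ invariant. Indeed, time averaging approximates it in norm by sequences with bounded energy transfer. So the $a_j(\varphi^\beta)$, with $\varphi$ supported in $(-x,0)\cup(0,x)$, define Fermi fields $c_j(\varphi)$ on $\cK$. By continuity these extend to $L^2((-x,x))$.

\emph{Step 2: the dynamics on $\cK$.} Fix $\chi$ supported in $(-\frac12,\frac12)$ and consider the sequence $\mathbf s=\mathbf s(\chi)$. On $\cH$ the following relations hold, for all $\varphi\in C_c^\infty((-1,1))$ and $|t|\leq\frac12$:
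\begin{itemize}
\item $\mathbf s$ is unitary and $\sigma_t(\mathbf s)=\mathbf s$;
\item its entries commute with the $a_j^\sharp(\varphi)$ and their adjoints;
\item $a^{\out}(\varphi)=\mathbf s\,a^{\inn}(\varphi)$.
\end{itemize}
By the Lieb--Robinson bound, they involve operators of a fixed range $x_0\beta$. For large $x$, it makes no difference whether these are formed with $K$ or with $K_\Lambda$. By \eqref{eq:contig}, the transfer principle applies to $\omega_{\beta,\Lambda}$. The Gibbs state of $\widetilde K_\infty$ is faithful. So the relations hold on $\cK$.

Thus the entries of $\mathbf s$ commute with $\widetilde K_\infty$, with each other and with their adjoints, and $\cK=\bigoplus_s\cK_s$ is the sum of their joint eigenspaces. They commute with the fields $c_j(\varphi)$ near the origin. By \eqref{eq:prop} they commute with all of them.

On $\cK_s$ the dynamics acts on these fields as follows.
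\begin{itemize}
\item Away from $0$ and $\pm x$ it translates the test functions.
\item At the far end, $\varphi^\beta$ satisfies the Dirichlet condition if the values of $\varphi$ at the two endpoints differ by the phase $\ex^{2\iu k_F(\Lambda+1)}$. The proof of \eqref{eq:prop} applies to smooth functions with this quasi-periodicity, and the phase has a limit.
\item Near $0$ it translates $a^{\inn}(\varphi)=c(\varphi1_{(-1,0)})+s^*c(\varphi1_{(0,1)})$.
\end{itemize}
So the dynamics is quasi-free. Its generator is $P$ on $L^2((-x,x);\C^2)$, with unitary matching conditions at $0$ and at $\pm x$. The spectrum of this generator consists of two progressions with step $\pi/x$.

\emph{Step 3: the count.} The occupation numbers of the eigenmodes commute with $\widetilde K_\infty$. Since $\widetilde K_\infty\geq0$, each joint eigenvector contains only finitely many particles and holes. So $\cK_s$ is a Fock space tensored with the space of its vacuum vectors. Choose an orthonormal basis of vacuum vectors for all $s$, consisting of eigenvectors of $\widetilde K_\infty$. Let $y_i\geq0$ be their energies and $s_i$ their values of $\mathbf s$. Comparing \eqref{eq:prog} with \eqref{eq:trace}, we get
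\[
\sum_i\ex^{-ty_i}=g\,\ex^{\Or(t/x)},\qquad t>0 .
\]
Letting $t\to0$, we see that the number of terms equals $g$. Taking $t=1$, we then get $\ex^{-y_i}=1+\Or(g/x)$ for each $i$.

By \eqref{eq:prog} again, the distribution of $\mathbf s$ in the Gibbs state of $\widetilde K_\infty$ is within $\Or(g/x)$ of $g^{-1}\sum_i\delta_{s_i}$ in total variation. By \eqref{eq:close}, this distribution converges weakly to $m$ as $x\to\infty$. The set of measures of the form $g^{-1}\sum_{i\le g}\delta_{s_i}$ is weakly compact, so it contains $m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(a),(b)}
Part (a) follows from Proposition \ref{prop:count}, since $S(\beta)\to F_0(\infty)$.

For (b), list the monomials $X_1,X_2,\dots$ whose test functions belong to a countable $L^2$-dense subset of $C_c^\infty(\R)$. Choose the $s_i(\beta)$ so as to minimize
\[
\sum_k2^{-k}\min\Big\{1,\Big|\omega_\beta(X_k)-\frac1g\sum_i\omega_{s_i,1}(X_k)\Big|\Big\}.
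\]
By \eqref{eq:mix} and Proposition \ref{prop:count}, the minimum tends to zero along every sequence and every ultrafilter. So it tends to zero. This proves (b) for the $X_k$. The general case follows because the fields in $\fA$ are $L^2$-continuous in the test function. \qed

\subsection{Proof of Theorem \ref{thm:main}(c)}
Let $X=X^*$ be gauge-invariant and of range $\Lambda_0\leq x_0\beta$. Put $\Lambda:=\Lambda_0+\lceil\beta\rceil$ and $r:=\beta'/\beta$, at first with $\beta'<\infty$. We use the Peierls--Bogoliubov inequality and \eqref{eq:comp} at inverse temperature $\beta'$, for the enlarged sample. This gives
\begin{align*}
\omega_{\beta'}(X)&\leq\tfrac1r\log\Tr\ex^{-r(\beta K_\Lambda-X)}-\tfrac1r\log\Tr\ex^{-r\beta K_\Lambda}+C\\
&\leq\log\Tr\ex^{-\beta(K_\Lambda-E_\Lambda)+X}+C\\
&\leq\log\omega_\beta(\ex^X)+\log\Tr\ex^{-\beta(K_\Lambda-E_\Lambda)}+C' .
\end{align*}
The last line uses \eqref{eq:comp} at $\beta$ and the Golden--Thompson inequality. The remaining trace is bounded, by \eqref{eq:exc} and \eqref{eq:levels}. So \eqref{eq:transfer} holds for $\omega_{\beta'}$, uniformly in $\beta'$, and hence also for $\beta'=\infty$.

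Let $\omega'$ be the limit of $\omega_{\beta'}$ on $\fA$. By the transfer principle, $\omega'(Y^*Y)=0$ for each polynomial $Y$ which vanishes on $\cH$. Such polynomials form an ideal, so they also vanish in the GNS representation of $\omega'$. In that representation $\mathbf s$ is therefore central, its joint spectrum lies in $\{s_1,\dots,s_g\}$, and \eqref{eq:lin} holds.

The state $\omega'$ is a KMS state at inverse temperature $b$, or a ground state if $b=\infty$. As in the proof of \eqref{eq:mix}, it is a convex combination of the $\omega_{s_i,b}$. The measure $m$ is determined by $\omega$, so the $s_i$ are the limits of the $s_i(\beta)$, up to their order. We finish by choosing the $p_i(\beta)$ as minimizers, as in the proof of (b). \qed

\section{Proofs of the corollaries}\label{sec4}

\subsection{Proof of Corollary \ref{cor:LB}}
We use Lemma \ref{lem:cur} with $\eps=1$. In the state $\omega_{s,1}$, a bilinear in the outgoing field of lead $j$ is a bilinear in $\sum_ks_{jk}a_k^{\inn}$, and its expectation does not depend on $s$. Also $|s_{12}|=|s_{21}|$. With the scalar product \eqref{eq:w}, we find that $-(Y_1^{(l)};\tau^{u\beta}(Y_2^{(k)}))$ equals
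\[
\cT(\beta)\Big(\langle D_l(\check w),D_k(w_u)\rangle_\sw+\langle D_l(w),D_k(\check w_u)\rangle_\sw\Big)+o(1).
\]
By \eqref{eq:moments}, for real $f_1,f_2$,
\begin{align*}
\langle D_0(f_1),D_0(f_2)\rangle_\sw&=\frac1{2\pi}\int f_1f_2,\qquad\qquad\langle D_0(f_1),D_1(f_2)\rangle_\sw=0,\\
\langle D_1(f_1),D_1(f_2)\rangle_\sw&=\frac\pi6\int f_1f_2+\frac1{24\pi}\int f_1'f_2' .
\end{align*}
For $u\geq0$ the supports of $w$ and $\check w_u$ are disjoint. For $x\in\supp\check w$ and $t\geq2$ we have $\int_0^tw(x+u)\,\di u=1$ and $\int_0^tw'(x+u)\,\di u=0$. Since $\int\check w=1$, this proves (a).

For (b) we apply Theorem \ref{thm:main}(b). The terms containing $a_1^{\inn}(\varphi)^*a_2^{\inn}(\varphi)$ or its adjoint vanish, because $\omega_{s,1}$ is invariant under separate gauge transformations of the two incoming fields. \qed

\subsection{Proof of Corollary \ref{cor:FL}}
Let $\varphi\in C_c^\infty((0,\infty))$ and $\chi\in C_c^\infty((-\infty,0))$ be such that
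\[
I:=\iu\int\overline{\varphi(x)}\,\ex^{\iu\zeta x}\,\di x\int\chi(x)\,\ex^{-\iu\zeta x}\,\di x\neq0 .
\]
We compute in two ways
\[
\Gamma_{jk}:=\iu\int_0^\infty\ex^{\iu\zeta t}\,\omega_\beta\big(\{\tau^{t\beta}(a_j(\varphi^\beta)),a_k^*(\chi^\beta)\}\big)\,\di t .
\]
Theorem \ref{thm:main}(b) and dominated convergence give $\Gamma=Ig^{-1}\sum_is_i(\beta)+o(1)$.

On the other hand, $\beta\Gamma$ is given by \eqref{eq:leadlead} and \eqref{eq:res} with $z=\zeta/\beta$. The translation-invariant part of the resolvent is negligible between the two packets, since they have opposite momenta. Moreover,
\[
\lambda=\ex^{-\iu k_F+\iu\zeta/L+\Or(\beta^{-2})},\qquad\lambda-\lambda^{-1}\to-\iu v,
\]
and $G_\beta(z)$ is bounded by \eqref{eq:Gbound}. The remaining Riemann sums give $\Gamma=I\,(1+\iu vG_\beta(z))+o(1)$. The last claim follows from Corollary \ref{cor:LB}. \qed

\appendix

\section{Integrating out the leads}\label{ApA}

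\subsection{The influence functional}
Let $K_S:=H_S-\mu\cN_S$. We replace lead $j$ by a general finite-dimensional bath, with a one-particle operator $\mathsf b_j(u)$, $0\leq u\leq\beta$. It is coupled by $V_j:=a_j^*(\gamma)d_j+d_j^*a_j(\gamma)$. We assume that $\partial_u+\mathsf b_j$ is invertible on antiperiodic functions, and let $\Delta_j(u,u')$ be the kernel of $\langle\gamma,(\partial_u+\mathsf b_j)^{-1}\gamma\rangle$. Let $\mathrm T$ denote time ordering.

The Dyson expansion in the $V_j$ and Wick's theorem for the baths give the usual hybridization expansion (see e.g.\ \cite{Gu}):
\begin{equation}\label{eq:infl}
\frac{\Tr\mathrm T\exp\big(-\int_0^\beta(K_S+\sum_j\dG_j(\mathsf b_j)+\sum_jV_j)\big)}{\Tr\mathrm T\exp\big(-\int_0^\beta\sum_j\dG_j(\mathsf b_j)\big)}=\cZ[\Delta].
\end{equation}
The trace in the denominator is over the baths. With $d_j^\#(u):=\ex^{uK_S}d_j^\#\ex^{-uK_S}$,
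\[
\cZ[\Delta]:=\Tr\Big(\ex^{-\beta K_S}\,\mathrm T\exp\sum_j\iint\Delta_j(u,u')\,d_j^*(u)\,d_j(u')\,\di u\,\di u'\Big).
\]
By H\"older's inequality for traces, a time-ordered Gibbs expectation of operators of norm one has modulus at most one. So $\cZ$ is an entire function of $\Delta\in L^1$.

Suppose that the $\mathsf b_j$ are constant and self-adjoint. The same expansion, with extra insertions, identifies the derivatives of $\cZ$, divided by $\cZ$, with time-ordered correlation functions of the $d_j^\#$ in the coupled Gibbs state. At such a $\Delta$ we thus have
\begin{equation}\label{eq:Holder}
|\mathrm D\log\cZ\,(k)|\leq\|k\|_{L^1},\qquad|\mathrm D^2\log\cZ\,(k,k')|\leq2\|k\|_{L^1}\|k'\|_{L^1}.
\end{equation}

\subsection{A bound on the Green function}
Let all $\mathsf b_j$ equal one constant self-adjoint $\mathsf b$. The Fourier coefficients of $\Delta$ are then the values of $\Delta(z):=\langle\gamma,(\mathsf b-z)^{-1}\gamma\rangle$ at $z=\iu\nu$, $\nu\in\frac\pi\beta(2\Z+1)$.

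We give the odd operators the scalar product $\langle A,B\rangle:=\omega(\{A^*,B\})$, where $\omega$ is the coupled Gibbs state. The commutator $\mathsf K$ with the coupled Hamiltonian is self-adjoint, and $G(z)_{jk}=\langle d_j^*,(\mathsf K-z)^{-1}d_k^*\rangle$. The creation operators form an isometric copy of the one-particle space, and
\[
\mathsf Ka_j^*(f)=a_j^*(\mathsf bf)+\langle\gamma,f\rangle\,d_j^* .
\]
Let $X:=(\mathsf K-z)^{-1}\sum_kx_kd_k^*$ with $x\in\C^M$ and $\im z>0$. Its component along $d_j^*$ is $(Gx)_j$. By the last formula, its component in bath $j$ is $-(Gx)_j(\mathsf b-z)^{-1}\gamma$. Bessel's inequality gives
\[
\im\langle x,Gx\rangle=\im z\,\langle X,X\rangle\geq\big(\im z+\im\Delta(z)\big)\,|Gx|^2 .
\]
Hence, whatever the sample, for all non-real $z$,
\begin{equation}\label{eq:Gbound}
\|G(z)\|\leq\big(|\im z|+|\im\Delta(z)|\big)^{-1}.
\end{equation}
The same computation gives the known formula (compare \cite{LL})
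\begin{equation}\label{eq:leadlead}
\langle a_j^*(f),(\mathsf K-z)^{-1}a_k^*(f')\rangle=\delta_{jk}\langle f,rf'\rangle+\langle f,r\gamma\rangle\,G(z)_{jk}\,\langle\gamma,rf'\rangle,
\end{equation}
where $r:=(\mathsf b-z)^{-1}$. Both formulas pass to infinite leads.

Now let $\Delta$ and $\Delta'$ come from two such baths. Their convex combinations $\Delta^{(t)}$ come from the direct sum of the baths. By Parseval's identity,
\[
\partial_t\log\cZ[\Delta^{(t)}]=-\sum_\nu\partial_t\Delta^{(t)}(\iu\nu)\,\Tr G^{(t)}(\iu\nu).
\]
We insert \eqref{eq:Gbound} and use $\int_0^1(ta+(1-t)a')^{-1}\di t\leq(aa')^{-1/2}$. With all functions evaluated at $\iu\nu$, this yields
\begin{equation}\label{eq:hyp}
\Big|\log\frac{\cZ[\Delta]}{\cZ[\Delta']}\Big|\leq M\sum_\nu\frac{|\Delta-\Delta'|}{(|\nu|+|\im\Delta|)^{1/2}(|\nu|+|\im\Delta'|)^{1/2}} .
\end{equation}

\subsection{Proof of Lemma \ref{lem:comp}}
For non-real $z$, let $\lambda$ solve $\lambda+\lambda^{-1}=\mu+z$ with $|\lambda|<1$. On the half-line,
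\begin{equation}\label{eq:res}
(h-\mu-z)^{-1}(n,n')=\frac{\lambda^{|n-n'|}-\lambda^{n+n'}}{\lambda-\lambda^{-1}},\qquad\Delta_\infty(z)=-\lambda .
\end{equation}
For $z=\iu\nu$, writing $\lambda$ in polar form gives
\begin{equation}\label{eq:lambda}
|\lambda|\leq(1+|\nu|/2)^{-1},\qquad|\im\lambda|\geq\tfrac v2|\lambda|,\qquad|1-\lambda^2|\geq c .
\end{equation}
On $\{1,\dots,\Lambda\}$, the resolvent maps $\delta_1$ to the vector
\[
\psi^\Lambda(n)=-\frac{\lambda^n\,(1-\lambda^{2(\Lambda+1-n)})}{1-\lambda^{2\Lambda+2}} .
\]
Therefore
\[
\Delta_\Lambda-\Delta_\infty=\frac{\lambda^{2\Lambda+1}(1-\lambda^2)}{1-\lambda^{2\Lambda+2}},\qquad\im\Delta_\Lambda=\nu\|\psi^\Lambda\|^2 .
\]
We have $(1-\lambda^{2k+2})-\lambda^2(1-\lambda^{2k})=1-\lambda^2$. So of any two consecutive numbers $|1-\lambda^{2k}|$, one is at least $c/2$. If $|\lambda|\leq\frac12$, all of them are at least $\frac34$. Together with $|\nu|\sum_{n\geq1}|\lambda|^{2n}=|\im\lambda|$, this gives
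\[
|1-\lambda^{2\Lambda+2}|^2\,|\im\Delta_\Lambda|\geq c\,|\nu|\sum_{n=1}^{\Lambda}|\lambda|^{2n}=c\,|\im\lambda|\,(1-|\lambda|^{2\Lambda}).
\]
By \eqref{eq:infl}, $R_\Lambda=\cZ[\Delta_\Lambda]$, and this converges to $\cZ[\Delta_\infty]$. We apply \eqref{eq:hyp} to $\Delta_\Lambda$ and $\Delta_{\Lambda'}$, and let $\Lambda'\to\infty$. The result is
\[
|\log R_\Lambda-\log R|\leq C\sum_\nu\frac{|\lambda|^{2\Lambda}}{(1-|\lambda|^{2\Lambda})^{1/2}}\leq C\,\frac\beta\Lambda\int_{c\Lambda/\beta}^\infty\frac{\ex^{-u/2}\,\di u}{(1-\ex^{-u})^{1/2}} .
\]
In the second step we used \eqref{eq:lambda}, bounded the sum by an integral over $\nu\geq\pi/(2\beta)$, and substituted $u=2\Lambda\log(1+\nu/2)$. This proves \eqref{eq:comp}.

Changing $\mu$ by $\delta$ in $K_S$ changes $\log\cZ$ by at most $N\beta|\delta|$. Changing it in the leads changes $\Delta_\infty(\iu\nu)$ by $\Or(|\delta|/(1+\nu^2))$. The denominators in \eqref{eq:hyp} are bounded below for infinite leads, so the effect on $\log\cZ$ is $\Or(\beta|\delta|)$. \qed

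\subsection{Proof of Lemma \ref{lem:far}}
Let $\mu':=\mu+\alpha/\beta$, $r_\nu:=(h-\mu'-\iu\nu)^{-1}$ and $\psi_\nu:=r_\nu\delta_1$. The class of admissible operators is closed under adjoints and under the transposition $\top$.

\emph{Step 1: reduction to one-particle quantities.} Let $m\in\{0,\pm1\}$. We apply \eqref{eq:infl} at chemical potential $\mu'$. To $h-\mu'$ we add $x\,\ex^{2\pi\iu mu/\beta}p$ in lead $j$, and $x'\ex^{-2\pi\iu mu/\beta}q$ in lead $k$. At $x=x'=0$ and for $m=0$,
\[
\partial_x\log\cZ=-\beta\,\big[\omega^\alpha_{\beta,\Lambda}(\dG_j(p))\big],\qquad\partial_x\partial_{x'}\log\cZ=\beta^2\,\big[(\dG_j(p^*);\dG_k(q))\big].
\]
For $m=\pm1$ the second formula holds with $\cL/(\cL-2\pi\iu m)$ inserted in the Duhamel product. The average of these two operators is $1-\Pi$.

By the resolvent expansion, the Fourier coefficients of $\partial_x\Delta$, $\partial_{x'}\Delta$ and $\partial_x\partial_{x'}\Delta$ are, up to signs, of the form
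\begin{equation}\label{eq:coef}
\psi_{\nu'}^\top p\,\psi_\nu,\qquad\psi_{\nu'}^\top q\,\psi_\nu,\qquad\psi_\nu^\top p\,r_{\nu'}q\,\psi_\nu+\psi_\nu^\top q\,r_{\nu''}p\,\psi_\nu,
\end{equation}
where $|\nu'-\nu|=|\nu''-\nu|=2\pi|m|/\beta$. The $L^1$ norm of a kernel is at most $\beta$ times the $\ell^1$ norm of its coefficients. By \eqref{eq:Holder}, it is enough to show that the first and the third sequence in \eqref{eq:coef} are negligible in $\ell^1$, and that the second one is polynomially bounded.

Since $|\nu|\geq\pi/\beta$ and $\Lambda\geq\beta^2/2$, the decay in \eqref{eq:lambda} lets us replace the finite leads by half-lines. Then $\psi_\nu(n)=-\lambda^n$. Admissible operators are supported in $n\geq c\sqrt\beta$, so
\[
\|p\psi_\nu\|\leq\beta^C(1+|\nu|/2)^{-c\sqrt\beta}.
\]
This gives the polynomial bound, and it disposes of the frequencies $|\nu|\geq\beta^{-1/4}$.

\emph{Step 2: no reflection.} We say that $f\in\ell^2(\Z)$ has \emph{type} $\pm$ if its norm is polynomially bounded and $\sum_nf(n)\ex^{\iu kn}$ is negligible in $L^2(\mp[0,\pi])$. If $f$ and $f'$ have the same type, then $f^\top f'$ is negligible. Translation-invariant operators of polynomially bounded norm preserve the type.

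Let $|\nu|\leq2\beta^{-1/4}$ and let $\pm$ be the sign of $\nu$. Then $\lambda=\ex^{\mp\iu k_F}+\Or(\beta^{-1/4})$. The $l$-th differences of $\ex^{\pm\iu k_Fn}\eta(n)\lambda^n$, extended by zero to $\Z$, have norm $\Or(\beta^{1/2-l/4})$. So $\eta\psi_\nu$ has type $\pm$. The same holds for any other smooth cutoff on a scale at least $c\sqrt\beta$. Consequently, $\psi_\nu^\top f$ is negligible if $f$ has type $\pm$ and is supported in $n\geq c\sqrt\beta$.

We claim that $p\psi_\nu$ has type $\pm$ for each admissible $p$. For $p=h^k\eta h^l$ this follows from $h\psi_\nu=(\mu'+\iu\nu)\psi_\nu+\delta_1$. Let $p=|\varphi^\beta\rangle\langle\chi^\beta|$. Either $\varphi^\beta$ has type $\pm$, or else $\overline{\chi^\beta}$ has type $\pm$ and $\langle\chi^\beta,\psi_\nu\rangle$ is negligible. This proves the claim.

It follows that $\psi_{\nu'}^\top p\psi_\nu$ and $\psi_\nu^\top p\psi_{\nu'}$ are negligible when $\nu$ and $\nu'$ have the same sign. In case (i) they are equal. In case (ii) the signs differ only if $\nu'=-\nu$. There $p=\xi_{\mu'}$, and since $\eta\delta_1=0$,
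\[
\psi_{\nu'}^\top\xi_{\mu'}\psi_\nu=\tfrac{\iu}2(\nu+\nu')\,\psi_{\nu'}^\top\eta\,\psi_\nu=0 .
\]
So the first sequence in \eqref{eq:coef} is negligible in both cases.

For the third sequence we split $r_{\nu'}$ as in \eqref{eq:res}. The translation-invariant part stands between $p^\top\psi_\nu$ and $q\psi_\nu$, which have the same type. Its contribution is negligible. The other part contributes a bounded multiple of $(\psi_\nu^\top p\psi_{\nu'})(\psi_{\nu'}^\top q\psi_\nu)$, and the first factor is negligible. The term with $\nu''$ is treated in the same way. \qed

\section{Estimates for the decoupled leads}\label{ApB}

Let
\[
\sw(y,y'):=\frac{\varrho(y-\alpha)-\varrho(y'-\alpha)}{y'-y}=-\int_0^1\varrho'\big(ty+(1-t)y'-\alpha\big)\,\di t .
\]
By Wick's theorem, the Duhamel product of $B_j(p)\Omega_0$ and $B_j(q)\Omega_0$ is
\begin{equation}\label{eq:w}
\langle p,q\rangle_\sw:=\iint\overline{\hat p(y,y')}\,\hat q(y,y')\,\sw(y,y')\,\di y\,\di y',
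\end{equation}
and $\cL$ acts on kernels as multiplication by $u:=y-y'$. The function $-\varrho'$ is an even probability density with variance $\pi^2/3$. So at fixed $u$, with $\bar y:=(y+y')/2$,
\begin{equation}\label{eq:moments}
\int\sw\,\di\bar y=1,\qquad\int\bar y\,\sw\,\di\bar y=\alpha,\qquad\int\bar y^2\,\sw\,\di\bar y=\alpha^2+\frac{4\pi^2+u^2}{12}.
\end{equation}

\begin{lemma}\label{lem:approx}
Let $D$ be a differential operator with coefficients in $C_c^\infty(O)$, where $O\subset\R$ is open. There are elementary operators $p_n$, with test functions in $C_c^\infty(O)$, such that $p_n\to D$ and $p_n^*\to D^*$ in $\nF\cdot$, in $\|\cdot\|_\sw$, and strongly on Schwartz functions.
\end{lemma}

\begin{proof}
The kernel $\hat D$ is polynomial in $\bar y$ and rapidly decreasing in $u$. Both weights are bounded by $C\min\{1,\ex^{|u|/2-|\bar y|}\}$, so both norms of $D$ are finite. Let $J_\delta$ be the convolution with a compactly supported mollifier. By dominated convergence, $J_\delta DJ_\delta\to D$ in all the stated senses. For small $\delta$, the operator $J_\delta DJ_\delta$ has a kernel in $C_c^\infty(O\times O)$. So it is a Hilbert--Schmidt limit of elementary operators of the required kind.
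\end{proof}

For an elementary $p$ whose test functions vanish near the origin, let $p^\beta$ be the operator obtained by replacing each $\varphi$ by $\varphi^\beta$.

\begin{lemma}\label{lem:free}
Consider the decoupled leads, with $\Lambda\geq\beta^2$.

\noindent{\rm (i)} If $\sqrt\beta\leq\ell\leq2\beta$, then $\nD{\cQ}^2+\nD{\Pi^{1/2}\beta\cE}^2\leq C\ell/\beta$.

\noindent{\rm (ii)} If $\ell=\eps L$ and $w$ is as in Lemma \ref{lem:cur}, then
\[
\nD{Y_j^{(k)}-\dG_j(p^\beta)}\to\|D_k(w-\check w)-p\|_\sw .
\]
\end{lemma}

\begin{proof}
All one-particle operators involved are supported in $n\leq C\beta$. The quantities in question are sums over $\nu$ of traces of the form $\Tr(p_1r_\nu p_2r_{\nu'})$. So \eqref{eq:lambda} lets us take $\Lambda=\infty$, with a negligible error.

We use the sine transform $(\mathcal Sf)(k):=\sqrt{2/\pi}\sum_n f(n)\sin kn$, $0<k<\pi$. It turns $h-\mu$ into $e(k)$. The Duhamel product becomes the integral of the kernels against $\sw(\beta e(k),\beta e(k'))\,\di k\,\di k'$. The kernel of $\theta$ is
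\[
\theta(k,k')=\frac1{2\pi}\sum_{n\in\Z}\vartheta(n/\ell)\big(\ex^{\iu(k-k')n}-\ex^{\iu(k+k')n}\big).
\]
The distance from $k+k'$ to $2\pi\Z$ is at least $|k-k'|$. So for each $l$,
\begin{equation}\label{eq:ker}
|\theta(k,k')|\leq C_l\,\ell\,(1+\ell|k-k'|)^{-l}.
\end{equation}
The observables $\cQ$ and $\beta\cE$ have the kernels $\theta(k,k')$ and $\frac\beta2(e(k)+e(k'))\theta(k,k')$.

(i) Suppose that $k$ or $k'$ lies outside a small fixed neighbourhood of $k_F$. Then either $|k-k'|\geq c$ or $\sw\leq C\ex^{-c\beta}$, and the contribution is negligible. Inside the neighbourhood we use the variables $y=\beta e(k)$ and $y'=\beta e(k')$, and integrate over $\bar y$ by \eqref{eq:moments}. The factor $\Pi=4\pi^2/(u^2+4\pi^2)$ cancels the growth in $u$ of the second moment. So both norms squared are at most
\[
C\,\frac{\ell^2}{\beta^2}\int_\R(1+c\ell|u|/\beta)^{-2}\,\di u=\Or(\ell/\beta).
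\]

(ii) We substitute $k=k_F-y/L$. Then $\beta e(k)\to y$, and $c|y|\leq|\beta e(k)|\leq C|y|$. Moreover, $\iu L^{-1/2}(\mathcal S\varphi^\beta)(k)$ converges in $L^2$ to the Fourier transform of $\varphi$. The function $L^{-1}\theta(k,k')$ converges pointwise to the kernel of multiplication by $\vartheta(\cdot/\eps)$.

The kernels of the currents are those of $\cQ$ and $\beta\cE$, multiplied by $-\iu\beta(e(k)-e(k'))$. Since $-\iu[P,\vartheta(\cdot/\eps)]=w-\check w$, they converge pointwise to the kernels of $D_0(w-\check w)$ and $D_1(w-\check w)$. The weight $\sw$ decays exponentially in $\min\{|y|,|y'|\}$ when $y$ and $y'$ have the same sign. Together with \eqref{eq:ker}, this justifies dominated convergence.
\end{proof}

\end{document}
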